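\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\title[The Density of States without Monotonicity]{The Density of States of Non-Monotone Random Operators on a Strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a self-adjoint random operator of finite range on $\ell^{2}(\Z,\C^{n})$ whose entries depend analytically on a stationary sequence of parameters with conditional densities. We prove that the density of states of $H$ is absolutely continuous apart from finitely many atoms. We assume no monotonicity, independence or moment condition, and the hopping terms need not be invertible. The proof rests on an algebraic identity for the matrix valued Cauchy transform of $H$, which also extends Kotani's localization criterion to non-monotone models. As an application, every non-scalar self-adjoint element of the group algebra of $\Z\wr\Z$ has purely absolutely continuous spectrum. Examples show that analyticity cannot be replaced by smoothness and that no H\"older estimate holds in this generality.
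\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of the density of states goes back to Wegner \cite{We}. In the Anderson model every eigenvalue increases with every random parameter, so that an average over the parameters has the effect of an average over the energy. The same monotonicity underlies the spectral averaging arguments of Kotani \cite{Ko}, of Delyon, L\'evy and Souillard \cite{DLS} and of Simon and Wolff \cite{SW}, which lead from positive Lyapunov exponents to point spectrum.

Many natural models are not monotone. Among them are alloy-type potentials that change sign, matrix valued potentials, Bogoliubov--de Gennes operators, and operators with random hopping. It is a long-standing problem to determine how much regularity survives for these models, and we refer to \cite{ESS} for an account. Bounds on the density of states have been obtained for particular classes by recovering some form of monotonicity, as in \cite{Kl}, \cite{Ve} and \cite{KMM}. Bourgain \cite{Bou} proved a volume dependent Wegner estimate through subharmonicity, and Elgart, Shamis and Sodin \cite{ESS} proved H\"older continuity at large disorder. In one dimension, spectral averaging has been extended to certain non-monotone models in \cite{BS} and to positive perturbations of block Jacobi matrices in \cite{SS}. For independent blocks, the theory of random matrix products gives H\"older continuity and localization under irreducibility assumptions (see \cite{KLS}, \cite{CS} and \cite{MS}). H\"older continuity does not exclude a singular continuous part.

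Our aim is to settle the question of absolute continuity in one dimension. We consider all covariant self-adjoint operators
$$ (H_{\omega}\psi)(x)=\sum_{|y-x|\leq r}H_{\omega}(x,y)\psi(y),\qquad \psi\in\ell^{2}(\Z,\C^{n}), $$
in which each block $H_{\omega}(x,y)$ is a real-analytic function of finitely many terms of a stationary sequence $\omega=(\omega_{x})_{x\in\Z}$. The only assumption on this sequence is that any finite set of its terms has a density conditionally on the others. Independent variables with a common density are the basic example.

Our principal result is Theorem \ref{DOS}: the density of states of every such operator is absolutely continuous off a finite set, and this set does not depend on the law of $\omega$. It is the non-monotone counterpart, on the strip, of the following theorem.

\begin{theorem}\cite{We}
If the potential of the Anderson model consists of independent variables with a common bounded density, then the density of states is absolutely continuous, with bounded density.
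\end{theorem}

In contrast with several of the works above, our result is confined to one dimension and is not quantitative. Some loss is unavoidable, since in our class the integrated density of states need not be H\"older continuous of any order (Example \ref{Dyson}).

Theorem \ref{DOS} is a special case of Theorem \ref{Main}, which asserts that, outside the same finite set, the spectral measure of $H_{\omega}$ almost surely avoids any Lebesgue null set that is insensitive to finitely many parameters. This is the form of spectral averaging that Kotani's argument needs. Corollary \ref{Loc} deduces pure point spectrum wherever no Lyapunov exponent vanishes.

Our final result concerns spectral measures on groups. Their Lebesgue decomposition is understood in two classical cases, for which we refer to the introduction of \cite{Bor}.

\begin{theorem}
Let $\Gamma$ be a finitely generated group that is virtually abelian or virtually free. The spectral measure of a self-adjoint element of $\C[\Gamma]$ has finitely many atoms and no singular continuous part.
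\end{theorem}

Theorem \ref{Wreath} gives the same conclusion for $A\wr\Z$, where $A$ is any torsion-free abelian group. In particular, every Cayley graph of $\Z\wr\Z$ has purely absolutely continuous spectrum. For suitable generating sets of this group, absence of eigenvalues was proved by Grigorchuk and Pittet \cite{GP}, who ask when such measures are absolutely continuous, and log-H\"older continuity was proved by Bordenave \cite{Bor}, who points out the lack of methods for absolute continuity.

As in \cite{We} and \cite{Kl}, we trade a derivative in the energy for derivatives in the parameters. The new point is that this can always be done, up to a discrete divergence and an algebraic function of the energy. The exchange takes place in a Lie algebra that plays the role of the Zariski closure of the transfer matrices in the work of Goldsheid and Margulis \cite{GM}. Treating the energy as a differential parameter of a difference equation is in the spirit of \cite{HS}, although we use no results from either theory.

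Section \ref{Prelim} fixes the setting and collects the analytic and algebraic tools. In Section \ref{Formal} we study the formal solutions of the eigenvalue equation and construct the Lie algebra. Section \ref{Cauchy} derives the identity for the Cauchy transform. Theorems \ref{Main} and \ref{DOS} are proved in Section \ref{Singular}, and Section \ref{Groups} treats wreath products. Section \ref{Examples} contains examples that mark the limits of these results.

\section{Preliminaries}\label{Prelim}

\subsection{Random Operator Preliminaries}

Let $X\subset\R^{d}$ be open and connected, let $\Omega=X^{\Z}$, and let $(T\omega)_{x}=\omega_{x+1}$. We number the real coordinates by $\omega_{x}=(t_{dx},\ldots,t_{dx+d-1})$ and write $\partial_{j}=\partial/\partial t_{j}$. Let $\OO$ be the ring of complex valued real-analytic functions of finitely many of the $\omega_{x}$. It is an integral domain, since $X$ is connected.

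An \textit{analytic family} is a matrix $H=(H(x,y))_{x,y\in\Z}$ with blocks in $M_{n}(\OO)$ such that, for some $r\geq1$, we have $H(x,y)=0$ when $|x-y|>r$, and
$$ H_{\omega}(y,x)=H_{\omega}(x,y)^{\ast},\qquad H_{\omega}(x+1,y+1)=H_{T\omega}(x,y). $$
A matrix with finitely many non-zero blocks will be called \textit{local}. Each $\partial_{j}H$ is local. We write $\chi_{\Lambda}$ for the projection onto the sites in $\Lambda\subset\Z$.

A probability measure $\PP$ on $\Omega$ is \textit{regular} if it is $T$-invariant and, for every finite $J\subset\Z$, the conditional law of $\omega_{J}=(\omega_{x})_{x\in J}$ given the remaining coordinates is almost surely absolutely continuous. Stationary Markov chains with transition densities are regular, for instance.

\begin{lemma}\label{recur}
Let $\PP$ be $T$-invariant. Almost every $\omega$ has the following properties.
\begin{enumerate}
\item For every $p\geq1$, every finite $J$ and every neighborhood $O$ of $\omega_{J}$, the set of $\ell$ with $(T^{p\ell}\omega)_{J}\in O$ has positive lower density in both the positive and the negative integers.
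\item $H_{\omega}$ is essentially self-adjoint on the finitely supported vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) it suffices to consider sets $O$ in a countable base. By Birkhoff's theorem, the frequency of visits to the corresponding cylinder, in either direction, is its conditional probability given the $T^{p}$-invariant sets. This is positive almost everywhere on the cylinder.

By (1), there are sites $a\to-\infty$ and $b\to\infty$ within distance $r$ of which the entries of $H_{\omega}$ are bounded by a fixed constant. Suppose that $\psi\in\ell^{2}$ and $H_{\omega}\psi=\pm i\psi$. Only the terms that cross $a$ or $b$ contribute to the imaginary part of $\langle\chi_{[a,b)}\psi,H_{\omega}\psi\rangle$. Hence $\|\chi_{[a,b)}\psi\|^{2}\to0$, and $\psi=0$.
\end{proof}

Property (2) is unaffected by shifts and by changes of finitely many coordinates. When it holds, we write $e_{\omega}$ for the spectral measure of $H_{\omega}$ and $G_{\omega}(z)=(H_{\omega}-z)^{-1}$. The blocks of $G_{\omega}$ are the Cauchy transforms of the matrix valued measures $e_{\omega}(\cdot)(x,y)$. The \textit{density of states} is the probability measure
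$$ \nu(\Delta)=\frac1n\,\EE\,\tr e_{\omega}(\Delta)(0,0). $$

A Borel set $S\subset\R\times\Omega$ is a \textit{negligible family} if each section $S_{\omega}\subset\R$ is Lebesgue null and $S_{\omega}=S_{\omega'}$ whenever $\omega$ and $\omega'$ differ in finitely many coordinates.

\subsection{Analytic Preliminaries}

For a finite measure $\mu$ on $\R$, put $g_{\mu}(z)=\int(t-z)^{-1}d\mu(t)$. The first assertion below is classical and the second is due to Poltoratski.

\begin{theorem}\cite{Po,JL}\label{Polt}
Let $\mu$ be a finite positive measure on $\R$ and $f\in L^{1}(\mu)$. For almost every $E$ with respect to the singular part of $\mu$,
$$ \lim_{\epsilon\downarrow0}|g_{\mu}(E+i\epsilon)|=\infty,\qquad \lim_{\epsilon\downarrow0}\frac{g_{f\mu}(E+i\epsilon)}{g_{\mu}(E+i\epsilon)}=f(E). $$
\end{theorem}

The next lemma is a consequence of the spectral averaging formula of Birman and Solomyak \cite{BiS}. We include a proof.

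\begin{lemma}\label{flat}
Let $\PP$ be regular and let $S$ be a negligible family. Almost surely, for every $j$, the signed measure $\Delta\mapsto\Tr(e_{\omega}(\Delta)\,\partial_{j}H_{\omega})$ vanishes on all Borel subsets of $S_{\omega}$.
\end{lemma}
\begin{proof}
Fix $j$ and an $\omega$ with property (2) of Lemma \ref{recur}. Let the single coordinate $t=t_{j}$ vary over an interval $[a,b]$ for which the configuration stays in $\Omega$. Write $H_{t}$ for the operator and $\rho_{t}$ for the signed measure. The set $S_{\omega}$ does not depend on $t$.

Let $f\in C_{c}(\R)$ have primitive $\Phi$, and let $H_{t}^{\Lambda}$ be the restriction of $H_{t}$ to a finite interval $\Lambda$ containing the support of $\partial_{j}H$. Then
$$ \int_{a}^{b}\Tr\big(f(H_{t}^{\Lambda})\,\partial_{j}H_{t}\big)\,dt=\Tr\Phi(H_{b}^{\Lambda})-\Tr\Phi(H_{a}^{\Lambda}). $$
By interlacing, the right hand side is at most $R\|f\|_{L^{1}}$ in modulus, where $R$ is the rank of $H_{b}-H_{a}$. As $\Lambda\uparrow\Z$, we have $f(H_{t}^{\Lambda})\to f(H_{t})$ strongly. It follows that $\int_{a}^{b}\rho_{t}\,dt$ is absolutely continuous.

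Thus $\int_{a}^{b}\rho_{t}(S_{\omega}\cap I)\,dt=0$ for all such $a,b$ and all intervals $I$ with rational endpoints. Therefore $\rho_{t}$ vanishes on the Borel subsets of $S_{\omega}$ for Lebesgue almost every $t$. Regularity and Fubini's theorem finish the proof.
\end{proof}

\begin{lemma}\label{poles}
Let $\PP$ be regular, let $S$ be a negligible family and let $0\neq D\in\OO[z]$. The set $Z_{D}=\{E\in\R:D(E,\cdot)\equiv0\}$ is finite, and almost surely
$$ D(E,T^{x}\omega)\neq0\quad\text{for all }x\in\Z\text{ and all }E\in S_{\omega}\setminus Z_{D}. $$
\end{lemma}
\begin{proof}
Finiteness holds because $\OO$ is a domain. Replacing $D$ by its shifts, we need only treat $x=0$. The square-free part of $D$ over the fraction field of $\OO$ has non-zero discriminant. Hence there is a finite $J$ such that, off the zero set of a non-zero analytic function of $\omega_{J}$, the roots of $D(\cdot,\omega)$ are given by countably many analytic functions $\eta(\omega_{J})$ defined on balls. After conditioning on the coordinates outside $J$, the set $S_{\omega}$ is a fixed null set.

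If $\eta$ is a real constant, then this constant lies in $Z_{D}$. If $\eta$ is not real valued, then it takes real values only on a null set. If $\eta$ is real valued and non-constant, then its gradient is non-zero almost everywhere, so that $\eta^{-1}(S_{\omega})$ is null. In every case $\eta^{-1}(S_{\omega}\setminus Z_{D})$ is null, and we conclude by regularity.
\end{proof}

\subsection{Algebraic Preliminaries}\label{Alg}

Let $F$ be the fraction field of $\OO$ and let
$$ \widehat{k}=\bigcup_{m\geq1}F((z^{-1/m})) $$
be the field of Puiseux series at infinity, with the non-archimedean absolute value $|a|=2^{\deg a}$. Let $\K\subset\widehat{k}$ consist of the series with complex coefficients that are algebraic over $\C(z)$. By Puiseux's theorem $\K$ is algebraically closed, and its elements converge for large $|z|$. Our base field is the compositum
$$ k=F\K\subset\widehat{k}. $$
The automorphism $\sigma f=f\circ T$ and the commuting derivations $\partial_{j}$, $\partial_{z}$ act termwise on $\widehat{k}$ and preserve $k$. The map $\sigma$ is isometric, fixes $\K$, commutes with $\partial_{z}$ and satisfies $\sigma\partial_{j}=\partial_{j+d}\sigma$.

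Since $k$ is algebraic over $F(z)$, each of its elements has the form
\begin{equation}\label{form}
\frac{1}{D}\sum_{\alpha=1}^{m}f_{\alpha}\gamma_{\alpha},\qquad 0\neq D\in\OO[z],\quad f_{\alpha}\in\OO,\quad\gamma_{\alpha}\in\K.
\end{equation}
In particular it depends on finitely many coordinates. In finitely many elements of $k$ we may substitute generic values for any of the $\omega_{x}$. This preserves algebraic identities and non-vanishing, and it commutes with the derivatives in the other coordinates. An element annihilated by every $\partial_{j}$ is unchanged by such substitutions, and so belongs to $\K$.

We use two facts about finite dimensional Lie algebras over a field of characteristic zero \cite[Chapter III]{Ja}.
\begin{itemize}
\item[(L1)] A Lie algebra of endomorphisms that acts completely reducibly is the direct sum of its center and its derived algebra, and the latter is semisimple.
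\item[(L2)] (Whitehead's lemma) If $\mathfrak{s}$ is semisimple, then every $1$-cocycle of $\mathfrak{s}$ with values in a finite dimensional module is a coboundary. In particular, every derivation of $\mathfrak{s}$ is inner.
\end{itemize}

\section{The Space of Formal Solutions}\label{Formal}

In this section there is no probability and no convergence. The matrix $H-z$ acts on all sequences $\psi:\Z\to k^{n}$, and it commutes with the $\sigma$-semilinear bijection
$$ (U\psi)(x)=\sigma(\psi(x-1)). $$
For a local matrix $B$ over $k$ we put $B^{(x)}=U^{x}BU^{-x}$, so that $B^{(x)}(y+x,y'+x)=\sigma^{x}B(y,y')$. Let $N$ be the kernel of $H-z$. Let $\mathcal{C}^{+}$ be the space of sequences that vanish for $x\ll0$ and $\mathcal{C}^{-}$ the space of those that vanish for $x\gg0$.

The following lemma replaces the transfer matrices, which need not exist, by retarded and advanced Green functions.

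\begin{lemma}\label{green}
The space $N$ is finite dimensional over $k$, and $H-z$ has an inverse $G^{\pm}$ on $\mathcal{C}^{\pm}$. The operator $G^{+}-G^{-}$ maps the finitely supported sequences onto $N$. Every $k$-linear endomorphism of $N$ has the form
$$ [B]:=(G^{+}-G^{-})B|_{N} $$
for some local matrix $B$ over $k$.
\end{lemma}
\begin{proof}
The restriction of $H-z$ to a finite interval is invertible, because its determinant is a non-zero polynomial in $z$. A solution is therefore determined on any interval by its values at the $2r$ adjacent sites. This gives $\dim N\leq2rn$. If $0\neq\psi\in N\cap\mathcal{C}^{+}$, then the supports of the solutions $U^{m}\psi$ have distinct left endpoints, so these solutions are linearly independent. Hence $H-z$ is injective on $\mathcal{C}^{+}$.

Now $\mathcal{C}^{+}$ is a left vector space of dimension $n$ over the division ring of skew Laurent series $\sum_{m\geq m_{0}}a_{m}U^{m}$ with $a_{m}\in k$, and $H-z$ is linear over this ring. Thus it is bijective. Its inverse commutes with $U$ and is given by a matrix with $G^{+}(x,y)=0$ for $x<y-R$, where $R$ is a constant. The case of $\mathcal{C}^{-}$ is symmetric.

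For $\psi\in N$, the sequence $f=(H-z)\chi_{[0,\infty)}\psi=-(H-z)\chi_{(-\infty,0)}\psi$ is finitely supported, and $(G^{+}-G^{-})f=\psi$. The last assertion follows because the coordinate evaluations span the dual of $N$.
\end{proof}

A \textit{connection} over a derivation $\partial$ of $k$ is an additive map $\nabla$ of a $k$-vector space into itself with $\nabla(av)=(\partial a)v+a\nabla v$. Two connections over the same derivation differ by a linear map. Differentiating $(H-z)\psi=0$, we see that
$$ \nabla_{j}^{\pm}\psi=\partial_{j}\psi-G^{\pm}(\partial_{j}H)\psi $$
defines connections on $N$ over $\partial_{j}$. Note that $\nabla_{j}^{+}\psi$ is the only solution that agrees with $\partial_{j}\psi$ for $x\ll0$. Consequently the $\nabla_{j}^{+}$ commute with one another. We also have
\begin{equation}\label{conn}
U\nabla_{j}^{\pm}U^{-1}=\nabla_{j+d}^{\pm},\qquad\nabla_{j}^{-}-\nabla_{j}^{+}=[\partial_{j}H].
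\end{equation}
These connections act on $\End N$ by commutators, and $U$ acts on it by conjugation. Define
$$ \mathfrak{h}=\operatorname{span}_{k}\{[\partial_{j}H]:j\in\Z\}\subset\End N. $$

\begin{lemma}\label{inv}
Each element of $N$ or $\End N$ is annihilated by $\nabla_{j}^{+}$ for $j\gg0$ and by $\nabla_{j}^{-}$ for $j\ll0$. A subspace of $N$ or $\End N$ that is invariant under some $U^{p}$, $p\geq1$, is invariant under all $\nabla_{j}^{\pm}$. In particular, $\mathfrak{h}$ is a Lie algebra, and it preserves every $U^{p}$-invariant subspace of $N$.
\end{lemma}
\begin{proof}
Choose a finite interval $\Lambda$ such that restriction to $\Lambda$ is injective on $N$. For $\psi\in N$ and $j\gg0$, both $\partial_{j}\psi$ and $G^{+}(\partial_{j}H)\psi$ vanish on $\Lambda$, so $\nabla_{j}^{+}\psi=0$. The same then holds for an endomorphism, since its matrix in a basis of $N$ depends on finitely many coordinates.

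Take a basis of a $U^{p}$-invariant subspace. It is annihilated by $\nabla_{j}^{+}$ for $j\geq j_{0}$, say. Its image under $U^{-p\ell}$ is a basis of the same subspace, annihilated by $\nabla_{j}^{+}$ for $j\geq j_{0}-dp\ell$. As $\ell$ is arbitrary, every $\nabla_{j}^{+}$ preserves the subspace. The arguments for $\nabla_{j}^{-}$ are symmetric.

By \eqref{conn}, such subspaces are preserved by each $[\partial_{j}H]$, acting by commutators in the case of $\End N$. This applies to $\mathfrak{h}$ itself, which is $U$-invariant.
\end{proof}

Among all $p\geq1$ and all strictly increasing chains of $U^{p}$-invariant subspaces, fix one of maximal length,
\begin{equation}\label{flag}
0=N_{0}\subset N_{1}\subset\cdots\subset N_{L}=N.
\end{equation}
Put $V=U^{p}$ and $M_{s}=N_{s}/N_{s-1}$. By maximality, no proper non-zero subspace of $M_{s}$ is invariant under a positive power of $V$. The Lie algebra $\mathfrak{h}$ and the connections $\nabla_{j}^{\pm}$ act on $M_{s}$, and the first two assertions of Lemma \ref{inv} hold for $M_{s}$ and $\End M_{s}$ with the same proof.

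\begin{proposition}\label{schur}
Each $M_{s}$ is a completely reducible $\mathfrak{h}$-module, and the only endomorphisms of $M_{s}$ that commute with $\mathfrak{h}$ are the scalars.
\end{proposition}
\begin{proof}
Since $V$ normalizes $\mathfrak{h}$, the sum of the simple submodules of $M_{s}$ is $V$-invariant, and so it equals $M_{s}$.

Let $\mathfrak{c}\subset\End M_{s}$ be the commutant of $\mathfrak{h}$. It is $V$-invariant, hence preserved by the $\nabla_{j}^{\pm}$. By \eqref{conn}, $\nabla_{j}^{+}$ and $\nabla_{j}^{-}$ agree on $\mathfrak{c}$, and we call their common restriction $\nabla_{j}$. The $\nabla_{j}$ commute, and each element of $\mathfrak{c}$ is annihilated by all but finitely many of them.

We claim that $\mathfrak{c}$ has a basis annihilated by all $\nabla_{j}$. For $J\subset\Z$, write $j\prec J$ if $t_{j}$ is a coordinate of $\omega_{J}$. Let $b$ be any basis of $\mathfrak{c}$, written as a column, and define matrices $C_{j}$ by $\nabla_{j}b=C_{j}b$. Choose a finite $J$ such that $C_{j}=0$ unless $j\prec J$. For $l\not\prec J$,
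$$ (\partial_{l}C_{j})b=\nabla_{l}\nabla_{j}b=\nabla_{j}\nabla_{l}b=0, $$
so the $C_{j}$ depend only on $\omega_{J}$. Conjugating $b$ by a high power of $V$, we obtain a second basis $Yb$ that is annihilated by $\nabla_{j}$ for all $j\prec J$. This means that
$$ \partial_{j}Y+YC_{j}=0\qquad(j\prec J). $$
Substitute generic values for the $\omega_{x}$ with $x\notin J$. We obtain an invertible matrix $Y_{0}$ that satisfies the same equations and depends only on $\omega_{J}$. Then $Y_{0}b$ is the required basis.

Let $\mathfrak{c}_{0}$ be the set of elements of $\mathfrak{c}$ annihilated by all $\nabla_{j}$. By the claim, $\mathfrak{c}_{0}$ is a finite dimensional $\K$-algebra that spans $\mathfrak{c}$ over $k$. Its elements are algebraic over $\K$, so their eigenvalues and traces on $M_{s}$ lie in $\K$. Suppose that $\mathfrak{c}_{0}\neq\K$. Then the elements of trace zero form a non-zero $\K$-space, on which conjugation by $V$ acts $\K$-linearly. Since $\K$ is algebraically closed, there is an element $a\neq0$ of trace zero with $VaV^{-1}=\lambda a$ for some non-zero $\lambda\in\K$. Hence $V$ permutes the finitely many eigenspaces of $a$. A power of $V$ fixes each of them, so there is only one and it equals $M_{s}$. Thus $a$ is a scalar of trace zero, a contradiction.
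\end{proof}

We can now express the derivative in the energy through the derivatives in the parameters.

\begin{proposition}\label{exchange}
There are a local matrix $Q$ over $k$ and elements $c_{j}\in k$, almost all zero, with the following property. If
\begin{equation}\label{defB}
B=\chi_{[0,p)}+Q^{(p)}-Q-\sum_{j}c_{j}\,\partial_{j}H,
\end{equation}
then $[B]$ preserves the flag \eqref{flag} and acts as a scalar on each $M_{s}$.
\end{proposition}
\begin{proof}
Let $\mathfrak{m}=\bigoplus_{s}\End M_{s}$ and let $\overline{\mathfrak{h}}$ be the image of $\mathfrak{h}$ in $\mathfrak{m}$. By Proposition \ref{schur} and (L1), $\overline{\mathfrak{h}}$ is the sum of its center and the semisimple algebra $\mathfrak{s}=[\overline{\mathfrak{h}},\overline{\mathfrak{h}}]$, and the center acts by scalars on each $M_{s}$. Therefore the centralizer of $\mathfrak{s}$ in $\mathfrak{m}$ also acts by scalars on each $M_{s}$. Note that $V$ normalizes $\mathfrak{s}$.

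For $\psi\in N$ we have $(H-z)\partial_{z}\psi=\psi$. Hence
$$ \nabla\psi=\partial_{z}\psi-G^{+}\chi_{[0,\infty)}\psi-G^{-}\chi_{(-\infty,0)}\psi $$
is a connection on $N$ over $\partial_{z}$. Conjugation by $V$ moves the cut from $0$ to $p$, so that
\begin{equation}\label{cut}
V\nabla V^{-1}-\nabla=[\chi_{[0,p)}].
\end{equation}

We next find a connection over $\partial_{z}$ that preserves the flag and normalizes $\mathfrak{s}$. Let $\nabla'$ differentiate the coordinates in a basis adapted to the flag. It preserves the flag, so it acts on $\mathfrak{m}$ by commutators. The map
$$ \mathfrak{s}\to\mathfrak{m}/\mathfrak{s},\qquad a\mapsto\nabla'a-a\nabla'\pmod{\mathfrak{s}} $$
is $k$-linear, and it is a $1$-cocycle by the Jacobi identity. By (L2), it has the form $a\mapsto aY-Ya$ for some $Y\in\mathfrak{m}$. Lift $Y$ to an endomorphism of $N$ that preserves the flag. Then $\nabla''=\nabla'+Y$ has both required properties, and so does $V\nabla''V^{-1}$.

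By Lemma \ref{green}, $\nabla''=\nabla+[Q]$ for a local matrix $Q$. Using \eqref{cut}, we find
$$ V\nabla''V^{-1}-\nabla''=[\chi_{[0,p)}+Q^{(p)}-Q]. $$
This linear map preserves the flag, and its image in $\mathfrak{m}$ normalizes $\mathfrak{s}$. As every derivation of $\mathfrak{s}$ is inner, that image is the sum of an element of $\mathfrak{s}$ and an element of the centralizer of $\mathfrak{s}$. The first summand is the image of some $\sum_{j}c_{j}[\partial_{j}H]\in\mathfrak{h}$, which proves the proposition.
\end{proof}

\section{The Cauchy Transform of an Analytic Family}\label{Cauchy}

The expansion of the Cauchy transform at infinity is the matrix
$$ G=-\sum_{m\geq0}H^{m}z^{-m-1} $$
over $\widehat{k}$. It satisfies $(H-z)G=1$, and $G(x,y)\to0$ in $\widehat{k}$ as $|x-y|\to\infty$. In general its entries depend on infinitely many coordinates and do not lie in $k$. We show that one linear combination of them does.

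\begin{theorem}\label{identity}
For the matrix $B$ in \eqref{defB}, the element $c=\Tr(GB)$ belongs to $k$.
\end{theorem}
\begin{proof}
Let $\widehat{N}$ be the space of solutions with values in $\widehat{k}^{n}$. Lemma \ref{green} holds over $\widehat{k}$ with the same matrices $G^{\pm}$, so $\widehat{N}=\widehat{k}\otimes_{k}N$. Let $\Sigma_{\pm}\subset\widehat{N}$ consist of the solutions that tend to $0$ as $x\to\pm\infty$. A solution satisfies $\psi=z^{-1}H\psi$, and the entries of $H$ have absolute value at most $1$. Considering the largest entry of $\psi$, we see that $\Sigma_{-}\cap\Sigma_{+}=0$. For finitely supported $f$,
$$ (G^{+}-G^{-})f=(G^{+}-G)f+(G-G^{-})f\in\Sigma_{-}+\Sigma_{+}. $$
Thus $\widehat{N}=\Sigma_{-}\oplus\Sigma_{+}$, and the projection $\Pi$ onto $\Sigma_{-}$ satisfies $\Pi[B]=(G^{+}-G)B|_{\widehat{N}}$. The finite rank operator $(G^{+}-G)B$ has range in $\widehat{N}$, whence
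\begin{equation}\label{traces}
\Tr(G^{+}B)-\Tr(GB)=\tr_{\widehat{N}}(\Pi[B]).
\end{equation}

We claim that $\Pi$ preserves each $\widehat{N}_{s}=\widehat{k}\otimes_{k}N_{s}$. Convergence in a finite dimensional $\widehat{k}$-space will mean convergence of all linear functionals. Those on $\widehat{N}$ are finite combinations of coordinate evaluations. Since $\sigma$ is isometric, it follows that $V^{m}\psi\to0$ as $m\to\mp\infty$ for $\psi\in\Sigma_{\pm}$.

Let $P$ be the space of $v\in\widehat{N}/\widehat{N}_{s}$ such that $V^{m}v\to0$ both as $m\to\infty$ and as $m\to-\infty$. It is $V$-invariant. If $A_{m}$ is the matrix of $V^{m}$ in a basis of $P$, then
$$ A_{-m}\,\sigma^{-pm}(A_{m})=1, $$
while both factors tend to $0$. Hence $P=0$. Now let $\psi\in\widehat{N}_{s}$. The classes of $\Pi\psi\in\Sigma_{-}$ and $\Pi\psi-\psi\in\Sigma_{+}$ modulo $\widehat{N}_{s}$ coincide, so they lie in $P$. Therefore $\Pi\psi\in\widehat{N}_{s}$, as claimed.

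Thus $\Pi$ induces a projection, of rank $\kappa_{s}$ say, on each $\widehat{k}\otimes_{k}M_{s}$. By Proposition \ref{exchange}, $[B]$ acts there as a scalar $\beta_{s}\in k$. The right hand side of \eqref{traces} equals $\sum_{s}\kappa_{s}\beta_{s}\in k$, and $\Tr(G^{+}B)\in k$ as well.
\end{proof}

We now regard this identity as one between functions. Write $c$, the $c_{j}$ and the entries of $Q$ and $Q^{(p)}$ in the form \eqref{form}, with a common denominator $D\in\OO[z]$. Finitely many algebraic functions $\gamma_{\alpha}$ occur, and they have finitely many singular points. Let $Z$ be the finite set consisting of $Z_{D}$ and the real parts of these points.

Remove from the upper half-plane the vertical segments that join the singular points in it to the real axis. On the remaining simply connected domain, each $\gamma_{\alpha}$ has a holomorphic branch given near infinity by its series, with the principal value of the roots of $z$. These branches extend continuously to $\R\setminus Z$. In this way $c$, $c_{j}$, $Q$ and $B$ become continuous functions on
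$$ \mathcal{D}=\{(z,\omega):\ \Im z\geq0,\ \Re z\notin Z,\ D(z,\omega)\neq0\}, $$
each depending on finitely many coordinates of $\omega$.

\begin{corollary}\label{analytic}
If $(z,\omega)\in\mathcal{D}$, $\Im z>0$ and $H_{\omega}$ is essentially self-adjoint, then
$$ \Tr\big(G_{\omega}(z)B(z,\omega)\big)=c(z,\omega). $$
\end{corollary}
\begin{proof}
After multiplication by $D$, Theorem \ref{identity} is an identity between Puiseux series with coefficients in $\OO$, which we may evaluate at $\omega$. If $H_{\omega}$ is bounded, all of these series converge for large $|z|$, and the result follows by analytic continuation.

In general, let $\omega^{m}$ agree with $\omega$ on $[-m,m]$ and equal a fixed point of $X$ elsewhere. The operators $H_{\omega^{m}}$ are bounded and converge to $H_{\omega}$ on a core, so $G_{\omega^{m}}(z)\to G_{\omega}(z)$ strongly. For large $m$, the values of $D$, $B$ and $c$ at $\omega^{m}$ and at $\omega$ coincide.
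\end{proof}

\section{Spectral Averaging and the Density of States}\label{Singular}

Throughout this section $Z$ is the finite set constructed above. It depends only on the analytic family $H$.

\begin{theorem}\label{Main}
Let $H$ be an analytic family, $\PP$ a regular measure and $S$ a negligible family. Then $e_{\omega}(S_{\omega}\setminus Z)=0$ almost surely.
\end{theorem}
\begin{proof}
Fix an $\omega$ that satisfies the conclusions of Lemmas \ref{recur}, \ref{flat} and \ref{poles}. The finite measure
$$ \mu(\Delta)=\sum_{x\in\Z}(1+x^{2})^{-1}\tr e_{\omega}(\Delta)(x,x) $$
has the same null sets as $e_{\omega}$. Let $W_{E}(x,y)$ be the density of $e_{\omega}(\cdot)(x,y)$ with respect to $\mu$. For $\mu$-almost every $E$, the kernel $W_{E}$ is positive semidefinite and
\begin{equation}\label{norm}
\sum_{x\in\Z}(1+x^{2})^{-1}\tr W_{E}(x,x)=1.
\end{equation}

Suppose that $\mu(S_{\omega}\setminus Z)>0$. The restriction of $\mu$ to $S_{\omega}$ is singular. By Theorem \ref{Polt} and Lemmas \ref{flat} and \ref{poles}, we may choose $E\in S_{\omega}\setminus Z$ with the properties just stated such that, for all $x,y$ and $j$,
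$$ \lim_{\epsilon\downarrow0}|g_{\mu}(E+i\epsilon)|=\infty,\qquad\lim_{\epsilon\downarrow0}\frac{G_{\omega}(E+i\epsilon)(x,y)}{g_{\mu}(E+i\epsilon)}=W_{E}(x,y), $$
$$ \Tr(W_{E}\,\partial_{j}H_{\omega})=0,\qquad(E,T^{x}\omega)\in\mathcal{D}. $$
Corollary \ref{analytic}, applied at $T^{x}\omega$, gives
$$ \Tr\big(G_{\omega}(z)B^{(x)}(z,\omega)\big)=c(z,T^{x}\omega) $$
for $z=E+i\epsilon$ and small $\epsilon>0$. Here
$$ B^{(x)}=\chi_{[x,x+p)}+Q^{(x+p)}-Q^{(x)}-\sum_{j}(\sigma^{x}c_{j})\,\partial_{j+dx}H. $$
Divide by $g_{\mu}(z)$ and let $\epsilon\downarrow0$. The right hand side disappears, and so do the terms that contain derivatives of $H$. Taking $x=p\ell$ and setting
$$ m_{\ell}=\sum_{y=p\ell}^{p\ell+p-1}\tr W_{E}(y,y),\qquad q_{\ell}=\Re\Tr\big(W_{E}\,Q^{(p\ell)}(E,\omega)\big), $$
we arrive at
\begin{equation}\label{div}
m_{\ell}=q_{\ell}-q_{\ell+1}\qquad(\ell\in\Z).
\end{equation}
By \eqref{norm}, the $m_{\ell}$ are non-negative, not all zero, and $O(1+\ell^{2})$. Hence $(q_{\ell})$ is non-increasing, non-constant and $O(1+|\ell|^{3})$.

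The function $Q(E,\cdot)$ depends on finitely many coordinates and is bounded near $\omega$. By Lemma \ref{recur}, there is a set $\mathcal{L}\subset\Z$, of positive lower density in both directions, such that $Q(E,T^{p\ell}\omega)$ is bounded for $\ell\in\mathcal{L}$. Positivity of $W_{E}$ gives $2\|W_{E}(x,y)\|\leq\tr W_{E}(x,x)+\tr W_{E}(y,y)$. Thus there are constants $C>0$ and $R\in\mathbb{N}$ with
\begin{equation}\label{local}
|q_{\ell}|\leq C\sum_{|l-\ell|\leq R}m_{l}=C\,(q_{\ell-R}-q_{\ell+R+1})\qquad(\ell\in\mathcal{L}).
\end{equation}

Suppose that $(q_{\ell})$ takes a negative value. Then $|q_{\ell}|$ is positive and non-decreasing for large $\ell$, and \eqref{local} yields
$$ |q_{\ell+R+1}|\geq|q_{\ell-R}|+C^{-1}|q_{\ell}|\geq(1+C^{-1})|q_{\ell-R}| $$
for all large $\ell\in\mathcal{L}$. The set $\mathcal{L}$ has a subset of positive lower density whose elements are more than $2R$ apart. Therefore $|q_{\ell}|$ grows exponentially as $\ell\to\infty$. If instead $(q_{\ell})$ takes a positive value, the same argument gives exponential growth as $\ell\to-\infty$. Both conclusions contradict the polynomial bound.
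\end{proof}

\begin{theorem}\label{DOS}
Let $H$ be an analytic family and $\PP$ a regular measure. The density of states $\nu$ is absolutely continuous on $\R\setminus Z$. In particular, it has finitely many atoms and no singular continuous part. If $\det H(0,r)$ is not identically zero, then $\nu$ is absolutely continuous on $\R$.
\end{theorem}
\begin{proof}
For a Borel null set $\Delta\subset\R$, apply Theorem \ref{Main} to $S=\Delta\times\Omega$. This gives $\nu(\Delta\setminus Z)=0$.

If $\det H(0,r)\not\equiv0$, then almost surely all of the blocks $H_{\omega}(x,x+r)$ are invertible, so that every eigenspace has dimension at most $2rn$. By stationarity,
$$ \sum_{x\in\Z}n\,\nu(\{E\})=\EE\Tr e_{\omega}(\{E\})\leq2rn, $$
and hence $\nu(\{E\})=0$ for every $E$.
\end{proof}

With Theorem \ref{Main} in place of monotone spectral averaging, the argument of \cite{Ko} and \cite{DLS} applies to non-monotone and correlated models.

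\begin{corollary}\label{Loc}
Let $H$ be an analytic family with $r=1$ and $\det H(0,1)\not\equiv0$, and let $\PP$ be regular and ergodic. Assume that $\log^{+}\|H(0,0)\|$ and $\log^{+}\|H(0,1)^{\pm1}\|$ are integrable. Let $I$ be an interval such that, for Lebesgue almost every $E\in I$, no Lyapunov exponent of the transfer matrices vanishes. Then almost surely $H_{\omega}$ has pure point spectrum in $I$, and its eigenfunctions with eigenvalues in $I\setminus Z$ decay exponentially.
\end{corollary}
\begin{proof}
Call $E$ \textit{hyperbolic} for $\omega$ if, for all large $a$, the hopping blocks on the half-lines $x\geq a$ and $x\leq-a$ are invertible and every polynomially bounded solution of $H_{\omega}\psi=E\psi$ on either half-line decays exponentially. This condition is unaffected by changing finitely many coordinates. It is also Borel in $(E,\omega)$. Indeed, the dimension of the space of solutions that are square summable against a given weight is the number of eigenvalues that stay bounded along an increasing sequence of Gram matrices.

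Let $S_{\omega}$ be the set of non-hyperbolic $E\in I$ if this set is null, and let $S_{\omega}$ be empty otherwise. By the theorems of Oseledets and Fubini, the first alternative holds almost surely. Theorem \ref{Main} shows that $\mu$-almost every $E\in I\setminus Z$ is hyperbolic, in the notation of its proof. For $\mu$-almost every $E$, the columns of $W_{E}$ are polynomially bounded solutions, and not all of them vanish. Thus $\mu$-almost every $E\in I\setminus Z$ is an eigenvalue. Finally, each eigenvalue in $I\setminus Z$ is an atom of $\mu$, and so is hyperbolic.
\end{proof}

\section{Spectral Measures on Wreath Products}\label{Groups}

For a discrete group $\Gamma$, a self-adjoint $y\in M_{n}(\C[\Gamma])$ acts on $\ell^{2}(\Gamma)^{n}$ by convolution. Let $\mu_{y}$ be its distribution with respect to the normalized canonical trace $\tau$. Since $\tau$ is faithful, $\mu_{y}$ has the same null sets as the spectral resolution of $y$.

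\begin{theorem}\label{Wreath}
Let $A$ be a torsion-free abelian group and let $y\in M_{n}(\C[A\wr\Z])$ be self-adjoint. Then $y$ has finitely many eigenvalues and no singular continuous spectrum. If $n=1$ and $y$ is not a scalar, then its spectrum is purely absolutely continuous.
\end{theorem}
\begin{proof}
We use the standard passage from wreath products to random operators (see \cite{KV}). The element $y$ is supported on a subgroup $\Z^{d}\wr\Z$, and $\mu_{y}$ may be computed there. We may take $d\geq1$. By the Fourier transform on the group of lamp configurations, we can write $y=\sum_{|m|\leq r}f_{m}u^{m}$. Here $u$ generates $\Z$, the $f_{m}$ are matrices of trigonometric polynomials on $(\mathbb{T}^{d})^{\Z}$, and $ufu^{-1}=f\circ T$.

Let $X=(0,2\pi)^{d}$, let $\PP$ be the product of the uniform measures, and put $H_{\omega}(x,x+m)=f_{m}(T^{x}\omega)$. The assignment $y\mapsto H$ is a $\ast$-homomorphism, and $\tau(y)=n^{-1}\EE\tr H(0,0)$. Thus the compactly supported measures $\mu_{y}$ and $\nu$ have the same moments, and Theorem \ref{DOS} gives the first assertion.

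Now let $n=1$. If $f_{m}\neq0$ for some $m\neq0$, we may choose $r$ with $f_{r}\neq0$ and use the last part of Theorem \ref{DOS}. Otherwise $\mu_{y}$ is the law of the non-constant analytic function $f_{0}$, which has no atoms.
\end{proof}

\begin{remark}
Theorem \ref{Wreath} characterizes the torsion-free groups among abelian groups. Suppose that $a\in A$ has order $m\geq2$, and regard $P=m^{-1}(1+a+\cdots+a^{m-1})$ as a projection in the group algebra of the lamp at the origin. The distribution of $u+u^{-1}+\lambda P$ is the density of states of an Anderson model with Bernoulli potential. For large $\lambda$, this measure has a singular continuous part \cite{CKM,MM}. This use of the Bernoulli model is due to Grabowski and Vir\'ag, as reported in \cite{GP}.
\end{remark}

\section{Examples and Counterexamples}\label{Examples}

\begin{example}
Neither analyticity nor regularity can be dropped from Theorem \ref{DOS}. Let $n=d=1$ and $X=(0,3)$, and put $H(x,x\pm1)=1$ and $H(x,x)=\lambda f(\omega_{x})$. Take a smooth $f$ that equals $0$ on $(0,1)$ and $1$ on $(2,3)$, and let the $\omega_{x}$ be independent and uniform on $(0,1)\cup(2,3)$. The potential is then Bernoulli, so $\nu$ has a singular continuous part for large $\lambda$ by \cite{CKM,MM}. The same operator arises from $f(t)=t-1$ and parameters with values in $\{1,2\}$.
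\end{example}

\begin{example}\label{Dyson}
Absolute continuity cannot be improved to a Wegner estimate. Let $n=r=1$, $H(x,x)=0$ and $H(x,x+1)=\omega_{x}$, where the $\omega_{x}$ are independent and uniform on $(1,2)$. Then $\nu$ is absolutely continuous by Theorem \ref{DOS}. However, by \cite{KV},
$$ \nu((-\epsilon,\epsilon))\sim\frac{C}{\log^{2}\epsilon}\qquad(\epsilon\downarrow0) $$
for some $C>0$. The integrated density of states is not H\"older continuous, and the density of $\nu$ belongs to no $L^{q}$ with $q>1$.
\end{example}

\begin{example}
The set $Z$ is needed. Let $\mathsf{C}_{\omega}:\ell^{2}(\Z,\C^{2})\to\ell^{2}(\Z,\C)$ be covariant and of finite range, with bounded analytic entries, and put
$$ H_{\omega}=\begin{pmatrix}0&\mathsf{C}_{\omega}\\ \mathsf{C}_{\omega}^{\ast}&0\end{pmatrix}. $$
The restriction of $H_{\omega}$ to $m$ sites has a kernel of dimension at least $m$. Hence $\nu(\{0\})\geq1/3$, whatever the law of the parameters.
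\end{example}

\begin{remark}
Lemmas \ref{flat} and \ref{poles} hold for bounded families on lattices of any dimension. The algebraic part of the proof does not, since the space $N$ is then infinite dimensional in general. We do not know whether Theorem \ref{DOS} holds for all analytic families on $\Z^{2}$, or Theorem \ref{Wreath} for $\Z\wr\Z^{2}$.
\end{remark}

\end{document}
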